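\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\A{\mathbb A}
\def\K{\mathbb K}\def\T{\mathbb T}\def\F{\mathbb F}\def\ve{\varepsilon}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cF{\mathcal F}\def\cL{\mathcal L}
\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\cU{\mathcal U}

\title[Ramification and growth of Hecke fields]
{Equidistribution of $\cL$-invariants of Siegel modular forms for $GSp_4$;
ramification and growth of Hecke fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove three results on genuine Siegel newforms of degree 2, fixed weight
$k\ge7$, trivial character and Iwahori level $p\to\infty$.
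First, the level $p$ ramifies in the Hecke field for a positive proportion of the
forms. Our lower bound for the proportion tends to $5/8$ as $k$ grows.
Second, essentially the same proportion of the Hecke fields have degree at least
a power of $p$. This is conditional on a zero-free strip, of any width, for
Rankin--Selberg $L$-functions.
Third, we find the limit distribution of the negative $p$-adic valuations of the
$\cL$-invariants. It has atoms with denominators 3 and 4, and the first two
results follow from this.
\end{abstract}
\maketitle

\section{Introduction}

This paper takes up the question on Hecke fields studied by Kim, Wakatsuki and
Yamauchi \cite{KWY}. We consider the ramification of Hecke fields, their degrees,
and $\cL$-invariants, in a family of Siegel cusp forms of prime level.

First, ramification. Let $B(p)\subset Sp_4(\Z)$ be the inverse image of a Borel
subgroup of $Sp_4(\F_p)$, and fix $k\ge4$. Let $HE_k(p)$ be the set of new Hecke
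eigenforms in $S_k(B(p))$, up to scalars. These are the eigenforms whose local
component at $p$ is an unramified twist of the Steinberg representation
\cite{Sc}. They are all genuine in the sense of \cite{KWY}, and their number
$d_{k,p}$ is $\asymp p^4$. The Hecke field $\Q_F$ is the number field generated by
the Hecke eigenvalues of $F$ outside $p$.

Hecke fields are known to be large when a character or a ramified local component
forces them to contain a large cyclotomic subfield (\cite{Br}, \cite{BPR}). In our
family the character is trivial and the local component at $p$ is defined over
$\Q$. Nevertheless the following holds.

\begin{thm}\label{ram}
For each $k\ge7$ there is an explicit $c_k>0$, with $c_k\to\frac58$ as
$k\to\infty$, which has the following property. Let $\ve>0$ and let $p$ be
sufficiently large. Then for at least $(c_k-\ve)d_{k,p}$ forms $F\in HE_k(p)$, the
prime $p$ ramifies in $\Q_F$ and
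$$|{\rm disc}\,\Q_F|^{1/[\Q_F:\Q]}\ge p^{\ve/4}.$$
\end{thm}

Second, degrees. Serre \cite{Se1} showed that elliptic eigenforms of bounded degree
have density zero as the level $N$ grows prime to a fixed prime. His method gives
degrees of size $(\log\log N)^{1/2}$ (\cite{Ro}, \cite{MS}). It was carried over to
higher rank in \cite{ST}, \cite{KWY}, \cite{SS}, and its count of the forms of
bounded degree was sharpened in \cite{SZ}. For elliptic newforms of prime level and
trivial character, the largest degree is $\gg\log\log N$ (\cite{LS}, \cite{BPR}),
and it is $\gg\log N$ for suitable $N$ \cite{BiM}. One expects most degrees to be as
large as a power of $N$. Let $\Pi_F$ be the transfer of $F$ to $GL_4$.

\begin{thm}\label{deg}
Fix $k\ge7$. Assume that there is $\theta<1$ such that
$L(s,\Pi_F\times\Pi_{F'})\ne0$ for ${\rm Re}(s)>\theta$, for all $p$ and all Galois
conjugate (possibly equal) $F,F'\in HE_k(p)$. Then for every $\ve>0$ there is
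$\delta>0$ such that, for all large $p$,
$$|\{F\in HE_k(p)\ |\ [\Q_F:\Q]\ge p^\delta\}|\ge(c_k-\ve)\,d_{k,p}.$$
\end{thm}

In particular, under GRH the majority of the Hecke fields have polynomial degree
once $k$ is large. We know of no earlier polynomial bound, even a conditional one,
for a family over $\Q$ of prime level and trivial character. We have not been able
to remove the hypothesis. Its analogue for Dirichlet $L$-functions was announced
in \cite{OA}. It is used only in Section \ref{last}.

Third, $\cL$-invariants. Fix $\overline\Q\subset\overline\Q_p$ and let $v(p)=1$. In
Section \ref{Linv} we attach to $F$ an element $\cL_F$ of the closure of $\Q_F$ in
$\overline\Q_p$. Put $n=k-3$, and let $W$ be the representation of $SO_5$ of highest
weight $(n,0)$. Its weights are the $\nu\in\Z^2$ with $|\nu_1|+|\nu_2|\le n$, and
$\dim W_\nu=1+\lfloor(n-|\nu_1|-|\nu_2|)/2\rfloor$. Put $\nu^+=\max|\nu_i|$ and
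$\nu^-=\min|\nu_i|$. With $[x]$ the Dirac mass at $x$, define
$$m_\nu=\begin{cases}\frac34\big[\frac{\nu^+}3\big]+\frac14[\nu^-],&\text{if }\nu^+>3\nu^-,\\[3pt]
\big[\frac{\nu^++\nu^-}4\big],&\text{otherwise,}\end{cases}
\qquad \mathfrak m_k=\sum_\nu\frac{\dim W_\nu}{\dim W}\,m_\nu .$$

\begin{thm}\label{slope}
Fix $k\ge4$. Let $\phi$ be a bounded continuous function on $[-\infty,\infty)$ which
vanishes on $[-\infty,1]$. Then
$$\lim_{p\to\infty}\frac1{d_{k,p}}\sum_{F\in HE_k(p)}\phi\big(1-v(\cL_F)\big)
=\int\phi\,d\mathfrak m_k .$$
\end{thm}

The constant in Theorem \ref{ram} is $c_k=\mathfrak m_k((1,\infty)\setminus\Z)$.

Our definition of $\cL_F$ is modelled on Teitelbaum's \cite{Te} and on the formula of
Greenberg and Stevens \cite{GS}. See \cite{GR} for other $\cL$-invariants in higher
rank; we do not need, and do not prove, a comparison with them. For $GL_2$, Breuil
and M\'ezard \cite{BrM} related $v(\cL)$ to the residual Galois representation, and
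the distribution of $v(\cL)$ for fixed $p$ and growing weight is studied in
\cite{BP} and \cite{An}.

The $\cL_F$ are the eigenvalues of an operator on harmonic cocycles on a tree. In
Sections \ref{Linv} and \ref{model} we compute this operator up to an error of rank
$O(p^3)$. In general, such an error can move all the eigenvalues of a $p$-adic matrix.
Here it cannot, because an archimedean estimate bounds the congruences between
eigenforms (Proposition \ref{cong}). This use of integrality resembles L\"uck's
approximation theorem \cite{Lu}.

As in \cite{KWY}, we use Arthur's classification. It enters only through Proposition
\ref{transfer}. Throughout, $p$ is large in terms of $k$ and of the parameters
$t,\sigma$ below, and implied constants may depend on these. Let $\K$ be a complete
algebraically closed extension of $\overline\Q_p$ with value group $\R$. We fix
compatible powers $p^r\in\K$ for $r\in\R$, and we put $\log p^r=0$.

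\section{Genuine forms of Iwahori level}

\subsection{Harmonic cocycles}
Let $G=SO(V)$, $\dim V=5$, be the inner form of $PGSp_4$ over $\Q$ which is compact at
$\infty$, non-split at $p$, and split at all other primes. It is the projective
similitude group of a definite binary hermitian form over the quaternion algebra of
discriminant $p$. We realize $W$ as the homogeneous polynomial functions of degree
$n$ on the isotropic cone of $V$. It has an invariant definite pairing
$\langle\ ,\ \rangle$.

The building of $G(\Q_p)$ is a tree $\mathcal T$. Every edge joins a vertex of
valence $p^2+1$ (\emph{type 1}) to a vertex of valence $p+1$ (\emph{type 2}). Let
$K^p\subset G(\A_f^p)$ be hyperspecial at each prime. Let $G^+\subset G(\Q_p)$ be the
subgroup on which the spinor norm has even valuation. Then $G(\Q)$ acts on the forest
$$G(\A_f^p)/K^p\times G(\Q_p)/G^+\times\mathcal T .$$
The stabilizers $\Gamma_o,\Gamma_e$ of vertices and edges are finite subgroups of
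$GL_5(\Q)$, so their orders are prime to $p$.

The orbits of vertices of types 1 and 2 are the classes in the non-principal and the
principal genus of quaternion hermitian lattices. By \cite{HI}, the masses
$\sum|\Gamma_o|^{-1}$ are $(p^2-1)/2880$ and $(p-1)(p^2+1)/2880$, and the class
numbers exceed them by $O(p)$ and $O(p^2)$. Hence there are $p^4/2880+O(p^3)$ orbits
of edges, and only $O(p^3)$ of them meet a vertex with $\Gamma_o\ne1$.

Let $\cC$ be the space of $G(\Q)$-equivariant functions $c$ from oriented edges to $W$
which change sign with the orientation. Let $M\subset\cC$ be the subspace of those
whose sum over the edges leaving any vertex is zero. It has codimension $O(p^3)$.
Write $e\to e'$ if $e'$ continues $e$ without backtracking. For $c\in M$ we have
\begin{equation}\label{harm}
c(e)=\sum_{e':\,e\to e'}c(e'),\qquad c(e')=\sum_{e:\,e\to e'}c(e).
\end{equation}
Put $(c,c')=\sum_e|\Gamma_e|^{-1}\langle c(e),c'(e)\rangle$, where $e$ runs over the
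orbits of unoriented edges. This form is definite over $\Q$, so it is non-degenerate
on $M$. The Hecke operators outside $p$ act through the first factor of the forest.

\begin{prop}\label{transfer}
The space $M\otimes\overline\Q$ has a basis of eigenvectors $c_F$, $F\in HE_k(p)$, such
that $c_F$ and $F$ have the same Satake parameters outside $p$. The $\Pi_F$ are
distinct, cuspidal, self-dual and tempered, of conductor $p^3$. Every $F$ is genuine.
\end{prop}
\begin{proof}
Harmonic cocycles on $\mathcal T$ form the dual of the Steinberg representation. So $M$
has one line for each occurrence of an automorphic representation $\pi$ of $G(\A)$
with $\pi_\infty=W$, with $K^p$-fixed vectors, and with $\pi_p$ the twist of Steinberg
by an unramified character $\chi$, $\chi^2=1$. The $L$-parameter
$\chi\otimes{\rm Sym}^3$ of $\pi_p$ is irreducible.

The infinitesimal character is $(n+\frac32,\frac12)$ with $n\ge1$. Hence the Arthur
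parameter of $\pi$ \cite{Is} is generic or of Saito--Kurokawa type. In the second
case a quadratic twist of $\pi$ is a theta lift from $Mp_2$, and its local components
have reducible $L$-parameters (\cite{Ga}; see also \cite{RW}). So the parameter is
generic, and by irreducibility at $p$ it is a cuspidal representation of $GL_4$.

For such a parameter every member of the global packet has multiplicity one, both on
$PGSp_4$ (\cite{Ar}, \cite{GT}) and on $G$ \cite{Is}. The packets at $p$ are
singletons, and Steinberg has one Iwahori-fixed line. This gives the bijection.
Temperedness is in \cite{We}.

Finally, a regular unipotent monodromy operator does not occur in an induced
parameter, a tensor product of two-dimensional ones, or an Asai parameter. A symmetric
cube lift has weight $(2l-1,l+1)$, which is scalar only for $k=3$.
\end{proof}

In particular, Galois conjugation permutes $HE_k(p)$. From now on we extend scalars
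to $\K$.

\subsection{Congruences between eigenforms}
Let $\T\subset{\rm End}(M)$ be the $\mathcal O_\K$-algebra generated by the Hecke
operators outside $p$. Let $\epsilon_F$ be the Hecke projector onto $\K c_F$.

\begin{prop}\label{cong}
There are $\eta_F\ge0$ with $p^{\eta_F}\epsilon_F\in\T$ and $\sum_F\eta_F=O(d_{k,p})$.
\end{prop}
\begin{proof}
We use near-orthogonality, as in \cite{DK}. By Cauchy's identity, the $m$-th
coefficient of $L(s,\Pi_F\times\Pi_{F'})$ for $p\nmid m$ is
$$a_{F,F'}(m)=\sum_\lambda s_\lambda(F)s_\lambda(F').$$
Here $\lambda=(\lambda_\ell)$ runs over families of partitions with
$\prod\ell^{|\lambda_\ell|}=m$, and $s_\lambda(F)\in\R$ is the product of the Schur
polynomials in the Satake parameters. The Hecke polynomials have integral
coefficients. So $m^{k-3/2}s_\lambda(F)$ is an algebraic integer of size $m^{O(1)}$.
It is Galois equivariant in $F$, and it is the eigenvalue of some $T_\lambda\in\T$.

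Let $\phi\ge0$ be smooth and compactly supported in $(0,\infty)$, with $\phi(1)=1$. Let
$X$ be a power of 16, and consider the matrix with entries
$\sum_{p\nmid m}a_{F,F'}(m)\phi(m/X)$. Its diagonal entries are at least 1, because of
the partition with four equal parts at $\ell=2$. For $F\ne F'$ the $L$-function is
entire, of conductor $p^{O(1)}$. Moving the Mellin integral to ${\rm Re}(s)=-1$ bounds
the entry by $p^{O(1)}/X$. So the matrix is invertible for some $X=p^{O(1)}$.

Hence there are $d_{k,p}$ operators $T_\lambda$ whose eigenvalues have size $p^{O(1)}$
and form a matrix with determinant $\Delta\ne0$. Since $\Delta^2\in\Z$, we get
$v(\Delta)=O(d_{k,p})$. Thus the determinant of the lattice
$\T\subset\prod_F\mathcal O_\K$ has valuation $\gamma=O(d_{k,p})$.

We finish as for the conductor of a singular curve \cite[Chapter IV]{Se2}. Take
$\eta_F$ minimal. The dual lattice $\T^\vee$ has $F$-th projection
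$p^{-\eta_F}\mathcal O_\K$. As the residue field is infinite, one element
$\omega\in\T^\vee$ generates all these projections. Now $\T\omega\subset\T^\vee$ gives
$\gamma-\sum\eta_F\ge-\gamma$.
\end{proof}

\section{The $\cL$-invariant}\label{Linv}

\subsection{Charts}
After scaling the form, $V_{\Q_p}$ is the sum of a hyperbolic plane and the anisotropic
space
$$V_0=\{w=(z,\bar z,y)\ |\ z\in\Q_{p^2},\ y\in\sqrt p\,\Q_p\}\subset\K^3,
\qquad q(w)=z\bar z+y^2 .$$
The isotropic lines are spanned by $\xi(\infty)$ and by the vectors
$\xi(w)=\xi(0)+w+q(w)\xi(\infty)$. The bilinear form satisfies
$$\xi(w)\cdot\xi(\infty)=-1,\qquad \xi(w)\cdot\xi(w')=-q(w-w').$$
The tree $\mathcal T$ is the tree of balls in $V_0$. Their radii lie in $p^{\Z/2}$,
and edges have length $\frac12$. An oriented edge $e$ points to a set $X_e$ of
isotropic lines.

A \emph{chart} is a translate of these coordinates by $G(\Q_p)$, possibly followed by
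the dilation $w\mapsto p^{-1/2}w$ in $G(\K)$. Every vertex $o$ is the unit ball in some
chart. The edges leaving $o$ are then indexed by $Z\cup\{\infty\}$, where
$$Z=\{(b,\bar b,0)\ |\ b^{p^2}=b\}\ \text{ in type 1},\qquad
Z=\{(0,0,b)\ |\ b^p=b\}\ \text{ in type 2}.$$
We denote a point of $Z$ simply by $b$; note that $\bar b=b^p$. We fix a
representative of each orbit of vertices, and such a chart for it.

We regard a homogeneous function of degree $n$ on the cone as a function of $w$.
Then $W$ is spanned by the $q^iP$ with $\deg P\le n-i$. The monomial
$z^i\bar z^jy^l$ has weight $(i+j+l-n,\,i-j)$.

Fix $0<t<\frac12$. At a vertex put $s=t$ in type 1 and $s=\frac12-t$ in type 2. If $e$
is the edge leaving $o$ towards $b\in Z$, let $A_e$ be the Banach space of series
$$\varphi=\sum_\alpha\varphi_\alpha h^\alpha,\quad h=w-b,\qquad
v_t(\varphi)=\min_\alpha\big(v(\varphi_\alpha)+s(|\alpha|-n)\big),$$
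which converge on the polydisc $v(h)\ge s$ in $\K^3$.

This does not depend on the chart. Indeed, take $b=0$. The point of $e$ at distance
$s$ from $o$ defines a self-dual valuation on $V_\K$. For it, $\xi(0)$, the three unit
vectors and $\xi(\infty)$ form an orthogonal basis with values $s,0,0,0,-s$. The
polydisc is the set of isotropic $\zeta$ with $v(\zeta\cdot\xi)=v(\zeta)+v(\xi)$, where
$\xi$ spans any rational isotropic line outside $X_e$. Moreover
$v_t(\varphi)=\inf_\zeta(v(\varphi(\zeta))-nv(\zeta))$.

For the edges \emph{entering} $o$ from $\infty$ and from $a\in Z$ we get the orthogonal
bases
\begin{equation}\label{inbasis}
w^\beta\quad\text{and}\quad q(w-a)^{n-|\beta|}(w-a)^\beta,
\qquad\text{with }v_t=s(n-|\beta|).
\end{equation}
The second comes from the first by the inversion $w\mapsto w^*=w/q(w)$. We also use
the coordinate $w^*$ on the edge leaving $o$ towards $\infty$.

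Let $e\to e'$ pass through $o$, and use a chart in which $e$ comes from $\infty$. If
$P\in W$ is the Taylor polynomial of degree $n$ of $\varphi\in A_e$ at the center of
$e'$, then
\begin{equation}\label{contr}
v_t(\varphi-P\text{ in }A_{e'})\ge v_t(\varphi\text{ in }A_e)+2s .
\end{equation}
On $W$ the valuation $v_t$ does not depend on the orientation of $e$. It is defined for
$0\le t\le\frac12$, and it is self-dual once $\langle\ ,\ \rangle$ is suitably scaled.
For $c\in\cC$ put $v_t(c)=\min_ev_t(c(e))$. Elements of $\T$ do not decrease $v_t$.

\subsection{Definition of $\cL_F$}
The next lemma is the usual extension theorem of Amice and V\'elu \cite{AV}.

\begin{lem}
For $c\in M$ there is a unique equivariant family of continuous functionals $\mu_e$ on
$A_e$ such that $\mu_e|_W=\langle c(e),\cdot\rangle$ and
$\mu_e=\sum_{e\to e'}\mu_{e'}$. Its values do not depend on $t$, and $c\mapsto\mu$ is
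defined over $\Q_p$.
\end{lem}
\begin{proof}
By \eqref{harm}, the map $(\mu_e)\mapsto(\sum_{e\to e'}\mu_{e'})$ preserves the affine
space of equivariant extensions of $c$. By \eqref{contr} it is a contraction, so it has
a unique fixed point. The same estimate shows that $\mu_e(\varphi)$ is the limit of the
sums $\sum_{e'}\langle c(e'),P_{e'}\rangle$. Here $e'$ runs over the edges at a growing
distance beyond $e$, and $P_{e'}$ is the Taylor polynomial of degree $n$ of $\varphi$ at
a point of $X_{e'}$. This gives the last assertion.
\end{proof}

A \emph{logarithm} for $e$ is a function $\lambda_e(\zeta)=\log(\zeta\cdot\xi)$, where
$\xi\in V_{\Q_p}$ spans an isotropic line outside $X_e$, or the average of such a
function over $\Gamma_e$. On the polydisc, the quotient of two of these linear forms is
a constant times $1+x$ with $v(x)\ge s$. Hence two logarithms for $e$ differ by an
analytic function of valuation $\ge0$. Choose the $\lambda_e$ equivariantly. For
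$c,c'\in M$, with $\mu$ attached to $c$, put
$$\cL(c,c')=\sum_o|\Gamma_o|^{-1}\sum_{e\to e'\text{ through }o}
\mu_{e'}\big(c'(e)\,(\lambda_e-\lambda_{e'})\big).$$
If each $\lambda_e$ is changed by $\varphi_e$, then by \eqref{harm} the inner sum changes by
\begin{equation}\label{change}
\sum_{e\text{ entering }o}\mu_e\big(c'(e)\varphi_e\big)
-\sum_{e\text{ leaving }o}\mu_e\big(c'(e)\varphi_e\big).
\end{equation}
These terms cancel in the sum over $o$. So $\cL(c,c')$ does not depend on the choice.

The same definition applies to every compact open subgroup in place of $K^p$. After
multiplication by the volume of that subgroup, it is compatible with pullback and
invariant under $G(\A_f^p)$. The same is true of $(\ ,\ )$. Hence the operator $L$ on
$M$ defined by
$$(Lc,c')=\cL(c,c')$$
commutes with $\T$. We define $\cL_F$ by $Lc_F=\cL_Fc_F$. The operator $L$ is defined
over $\Q_p$, and the Hecke eigenspace of $F$ is a line defined over $\Q_F$. Therefore
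\begin{equation}\label{rational}
\cL_F\in\Q_F\cdot\Q_p .
\end{equation}

\subsection{The main term}
Let $\cP$ be the following space of functions on $Z$. In type 1 it is spanned by the
$b^i\bar b^j$ with $i,j\ge0$, $\min(i,j)\le3n$ and $\max(i,j)\le3np$. In type 2 it is
spanned by the $b^i$ with $0\le i\le3n$. In both cases $\dim\cP=O(|Z|/p)$.
Orthogonality refers to the pairing $\sum_b\varphi(b)\varphi'(b)$. For $a,b\in Z$ we
write $d=b-a$.

\begin{lem}\label{cancel}
Let $\varphi\in\cP^\perp$ and $a\in Z$. Let $E$ be a Laurent monomial in $d,\bar d$ (in
$d$ for type 2), with total degree between $1$ and $2n$ and exponents $\ge-3n$. Then
$\sum_{b\ne a}E\,\varphi(b)=0$.
\end{lem}
\begin{proof}
It suffices to extend $E$ to an element of $\cP$ which vanishes at $b=a$. This is clear
if no exponent is negative. Otherwise we may assume that $E=d^m(d/\bar d)^j$ with
$m,j\ge1$. Now $d/\bar d=(\bar b^p-\bar a^p)/(\bar b-\bar a)$ is a polynomial of degree
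$p-1$ in $\bar b$.
\end{proof}

Write $c_b$ and $\mu_b$ for the values on the edge leaving $o$ towards $b$. Let
$M^0\subset M$ be defined by the following conditions, at each representative $o$ and
for all $|\alpha|\le2n$:
$$\big(b\mapsto\mu_b(h^\alpha)\big)\in\cP^\perp,\qquad \mu_\infty\big((w^*)^\alpha\big)=0 .$$
It has codimension $O(p^3)$. For $i=1,2$ define a form on $\cC$ by
$$\cB_i(c,c')=\sum_{o\text{ of type }i}|\Gamma_o|^{-1}\sum_{a\ne b\in Z}
\kappa(a,b)\langle c_b,c'_a\rangle,\qquad \kappa(a,b)=-\frac{\log q(b-a)}p\in\Z_p .$$

\begin{prop}\label{main}
For $c\in M^0$ and $c'\in M$,
$$v\big(\cL(c,c')-p\cB_1(c,c')-p\cB_2(c,c')\big)\ge v_t(c)+v_t(c').$$
\end{prop}
\begin{proof}
Let $c\ne0$, and let $\omega$ be the infimum of $v(\mu_e(\varphi))-v_t(\varphi)$ over all
$e$ and $\varphi\ne0$. We first show that $\omega\ge v_t(c)$. It suffices to prove
\begin{equation}\label{boot}
v(\mu_e(\Phi))-v_t(\Phi)\ge\min(v_t(c),\,\omega+s)
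\end{equation}
for each $e$ entering a representative $o$ and each $\Phi$ in \eqref{inbasis}. If
$|\beta|\le n$, then $\Phi\in W$ and this is clear. So let $|\beta|>n$.

Suppose that $e$ comes from $\infty$. Then $\mu_e(\Phi)=\sum_b\mu_b((b+h)^\beta)$. This
vanishes if $|\beta|\le2n$. Otherwise the term in $h^\alpha$ contributes at least
$\omega+s(|\alpha|+|\beta|-2n)\ge\omega+s$ to \eqref{boot}.

Suppose that $e$ comes from $a$. Then $\Phi$ is homogeneous of degree $j=2n-|\beta|<n$
in $w-a$, and $v_t(\Phi)=s(j-n)$. We have
$$\mu_e(\Phi)=\mu_\infty(\Phi)+\sum_\alpha\sum_{b\ne a}\Phi_\alpha(d)\,\mu_b(h^\alpha),$$
where $\Phi_\alpha$ is an integral Laurent polynomial, homogeneous of degree
$j-|\alpha|$. Since $\mu_\infty$ kills $W$, the first term is covered by \eqref{contr}.
The terms with $|\alpha|<j$ vanish by Lemma \ref{cancel}. Those with
$j\le|\alpha|\le n$ contribute at least $v_t(c)+s(|\alpha|-j)$, as $h^\alpha\in W$. The
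others contribute at least $\omega+s(|\alpha|-j)$. This proves \eqref{boot}.

Now change the logarithms separately at each $o$. By \eqref{change} and the bound on
$\omega$, the error has valuation at least $v_t(c)+v_t(c')$. For the edge entering from
$a\in Z\cup\{\infty\}$ we use $\xi(a)$. For the edges leaving towards $Z$ we use
$\xi(\infty)$, and for the edge leaving towards $\infty$ we use $\xi(0)$. The inner sum
in $\cL(c,c')$ becomes
$$-\sum_{a\ne b}\log q(d)\,\langle c_b,c'_a\rangle
-\sum_{a\ne b}\mu_b\Big(c'_a\log\frac{q(d+h)}{q(d)}\Big)
-\sum_a\mu_\infty\Big(c'_a\log\frac{q(w-a)}{q(w)}\Big).$$
The first sum is the main term.

In the second sum, consider the part of $c'_a$ of degree $j\le2n$ in $w-a$. In its
product with the logarithm, the coefficient of $h^\alpha$ is a homogeneous Laurent
polynomial of degree $j-|\alpha|$. The terms with $|\alpha|<j$ vanish by Lemma
\ref{cancel}. The others have valuation at least
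$$v_t(c)+v_t(c')+s(|\alpha|-j)-\max_{1\le i\le|\alpha|}v(i)\ \ge\ v_t(c)+v_t(c').$$

In the third sum, expand in $w^*$. The coefficients of $c'_a$ have valuation at least
$v_t(c')-ns$, and $q(w-a)/q(w)$ is an integral polynomial with constant term 1. The
terms with $|\alpha|\le2n$ vanish. The others satisfy the last display with $j=2n$.
\end{proof}

\section{The operator $L$ up to small rank}\label{model}

\subsection{Logarithmic kernels}
For a function $\varphi$ on $Z$, put
$$K_{m,m'}\varphi(a)=\sum_{b\ne a}\kappa(a,b)\,d^m\bar d^{m'}\varphi(b),\qquad
K_m\varphi(a)=\sum_{b\ne a}\kappa(a,b)\,d^m\varphi(b).$$
The first is for type 1 and $0\le m,m'\le n$. The second is for type 2 and $0\le m\le2n$.

\begin{lem}\label{kernel}
\begin{enumerate}
\item On $\cP^\perp$, the operator $K_{m,m'}$ raises valuations by at least $\min(m,m')$.
\item Modulo $p$ and up to rank $O(p)$, for $m\ge1$ we have
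$$K_{m,0}=-(m-1)!\,J^m,\qquad K_{0,m}=-(m-1)!\,\bar J^m,$$
where $J$ and $\bar J$ are commuting automorphisms.
\item Modulo $p$ and up to rank $O(1)$, for $m\ge1$ we have $K_m=-2(m-1)!\,J^m$, where
$J$ is an automorphism.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\Lambda=((b-a)^p-b^p+a^p)/p\in\Z[a,b]$. In type 1 we have
$d^p=\bar d+p\Lambda$ and $\bar d^p=d+p\bar\Lambda$. Hence
\begin{equation}\label{logs}
(p-1)\log(d\bar d)=\log(1+p\Lambda/\bar d)+\log(1+p\bar\Lambda/d).
\end{equation}
Let $m,m'\ge1$, and multiply the series for the last logarithm by $d^m\bar d^{m'}/p$. The
first $m$ terms lie in $\cP$ and vanish at $b=a$. The rest is divisible by $p^m$. The
other logarithm is symmetric, and (1) follows.

By \eqref{logs}, $\kappa\equiv\Lambda/\bar d+\bar\Lambda/d$ modulo $p$. The kernel
$d^{m-1}\bar\Lambda$ lies in $\cP$, so it has rank $O(p)$. Thus we may replace $K_{m,0}$
by the kernel $d^m\Lambda/\bar d\equiv d^{m-1}\Lambda\cdot\bar d^{p-1}$, which vanishes at
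$b=a$. Apply it to $b^i\bar b^j$, where $0\le i\le p-1-m$ and $0\le j\le p-1$. The
exponents of $b$ which occur lie in $[1,2p-3]$, and those of $\bar b$ lie in $[0,2p-2]$.
So only $b^{p-1}\bar b^{p-1}$ has non-zero sum over $\F_{p^2}$, and its sum is $-1$.

The coefficient of $\bar b^{p-1-j}$ in $\bar d^{p-1}$ is $\bar a^j$. The coefficient of
$b^{p-1-i}$ in $d^{m-1}\Lambda$ is
$$\frac1p\binom{p+m-1}{p-1-i}(-a)^{i+m}\equiv(-1)^m(m-1)!\,\frac{i!}{(i+m)!}\,a^{i+m}.$$
So in the basis $(-b)^i(-\bar b)^j/(i!\,j!)$ we can take $J$ and $\bar J$ to be the cyclic
shifts of $i$ and of $j$. This proves (2).

In type 2 we have $d^p=d+p\Lambda$, so $\kappa\equiv2\Lambda/d$. The same calculation
gives (3).
\end{proof}

\subsection{A function on the weights}
Fix an irrational $\sigma>1$. For a weight $\nu$ put $u=\nu_1+\nu_2$ and
$\bar u=\nu_1-\nu_2$. Define
$$\psi_1(x)=\begin{cases}x/2,&x\le-\sigma,\\-\sigma/2,&|x|\le\sigma,\\
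x/2-\sigma,&x\ge\sigma,\end{cases}\qquad
\psi_2(x)=\begin{cases}-\sigma/2,&x\le-2\sigma,\\x/4,&|x|\le2\sigma,\\
\sigma/2,&x\ge2\sigma,\end{cases}$$
$$\rho(\nu)=\min\big(\psi_1(\nu_1),\,\psi_2(u),\,\psi_2(\bar u)\big).$$
We have $\psi_1(x)+\psi_1(-x)=-\sigma$, and $\psi_2$ is odd. Hence
\begin{equation}\label{lip}
\begin{aligned}
\psi_1(x)+\psi_1(x')&\le-\sigma+\tfrac12\max(0,x+x'),\\
\psi_2(x)+\psi_2(x')&\le\tfrac14\max(0,x+x').
\end{aligned}
\end{equation}
The equality $\rho(\nu)=\psi_1(\nu_1)$ holds exactly on the three sets
$$\cN=\{\nu_1<-\sigma\},\quad \cS=\{|\nu_1|<\sigma\},\quad
\cU=\{\sigma<\nu_1<3\sigma,\ \nu_1+|\nu_2|<4\sigma\}.$$
On $\cN\cup\cU$, $\rho(\nu)$ is strictly smaller than $\psi_2(u)$ and $\psi_2(\bar u)$. The
remaining weights form the sets
$$\cQ=\{u,\bar u>2\sigma,\ u+\bar u>6\sigma\},\quad\{|\bar u|<2\sigma,\ u>4\sigma\},\quad
\{\bar u<-2\sigma,\ \nu_1>\sigma\},$$
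on which $\rho(\nu)=\psi_2(\bar u)$, and their images under $u\leftrightarrow\bar u$.

\begin{lem}\label{average}
$\displaystyle 2\sum_\nu\frac{\dim W_\nu}{\dim W}\,\rho(\nu)=-\int\max(\sigma,x)\,d\mathfrak m_k(x)$.
\end{lem}
\begin{proof}
Since $\rho$ is even in $\nu_2$, it suffices to compute its sum over the four weights
$\pm(\nu^+,\nu^-)$, $\pm(\nu^-,\nu^+)$. If $\nu^+<3\sigma$ and $\nu^++\nu^-<4\sigma$, then
$\rho=\psi_1(\nu_1)$ at all four, and the sum is $-2\sigma$.

Otherwise the first pair contributes $\psi_2(\nu^+-\nu^-)-\nu^+/2$. If $\nu^->\sigma$, the
second pair contributes $-\psi_2(\nu^+-\nu^-)-\nu^-/2$. If $\nu^-<\sigma$, it contributes
$-\sigma$, and $\nu^+-\nu^->2\sigma$. In every case the sum is
\[-\tfrac12\max(4\sigma,\ \sigma+\nu^+,\ \nu^++\nu^-)=-2\int\max(\sigma,x)\,dm_\nu(x).\qedhere\]
\end{proof}

Under the subgroup $SO_4$ which fixes the $y$-axis,
$W=\bigoplus_{r=0}^n{\rm Sym}^r\otimes{\rm Sym}^r$. The weights of the $r$-th summand are
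given by $u,\bar u\in\{-r,-r+2,\dots,r\}$. Define a rational matrix $E_r$, indexed by
these weights, whose only non-zero entries $(\nu,\nu')$ are as follows:
\begin{enumerate}
\item[(a)] $1$, if $\nu'=-\nu$, $\rho(\nu)=\psi_1(\nu_1)$ and $\rho(\nu')=\psi_1(\nu_1')$;
\item[(b)] $2/(u+u')$, if $u+u'>0$, $\bar u'=-\bar u$, $\rho(\nu)=\psi_2(\bar u)$ and
$\rho(\nu')=\psi_2(\bar u')$;
\item[(c)] the same as (b), with $u$ and $\bar u$ exchanged.
\end{enumerate}
No entry joins $\cN\cup\cU$ to its complement.

\begin{lem}\label{invert}
The block of $E_r$ indexed by the weights outside $\cN\cup\cU$ is invertible.
\end{lem}
\begin{proof}
Let $f(u,\bar u)$ be a real vector in its kernel. Recall that a Cauchy matrix
$(2/(u+u'))$ with distinct positive indices is positive definite. The set
$\{|\bar u|<2\sigma,\ u>4\sigma\}$ is joined only to itself, by such matrices. So $f$
vanishes on it and on its mirror image.

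Let $\cS_0\subset\cS$ be the part where $|u|<2\sigma$ or $|\bar u|<2\sigma$. If
$\nu\in\cS_0$ has $u<-2\sigma$ or $\bar u<-2\sigma$, then the row $-\nu$ has only the
entry (a). So $f(\nu)=0$.

Let $I$ be the set of $u\equiv r\pmod2$ with $2\sigma<u\le r$. Put $\cR=I\times I$ and
$H=(2/(u+u'))_{u,u'\in I}$. Put
$$\cR_2=\{(u,x)\in\cR\ |\ x-u<2\sigma\},\qquad \cR_3=\{(u,x)\in\cR\ |\ u-x<2\sigma\}.$$
Define $f_1=f$ on $\cQ$, $f_2(u,x)=f(u,-x)$ on $\cR_2$, and $f_3(u,x)=f(-u,x)$ on $\cR_3$.
Extend them by zero to $\cR$. The corresponding rows give
\begin{align*}
(H\otimes1)f_2+(1\otimes H)f_3&=0\quad\text{on }\cQ,\\
(H\otimes1)f_1+f_3&=0\quad\text{on }\cR_2,\\
(1\otimes H)f_1+f_2&=0\quad\text{on }\cR_3.
\end{align*}
Take the dot product of the first equation with $f_1$ and use the other two. This gives
$f_2\cdot f_3=0$. The last two equations also show that $(H\otimes1)f_1$ vanishes outside
$\cR_3$, and that $(1\otimes H)f_1$ vanishes outside $\cR_2$. Therefore
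$$f_1\cdot(H\otimes H)f_1=(H\otimes1)f_1\cdot(1\otimes H)f_1=f_2\cdot f_3=0,$$
and so $f_1=0$.

Now $f_2$ vanishes on $\cR_3$, so it is supported where $u>4\sigma$. The same is true of
$(1\otimes H^{-1})f_2$, and this region lies in $\cQ$. Taking the dot product of this
vector with the first equation gives $f_2\cdot(H\otimes H^{-1})f_2=0$. Hence $f_2=0$, and
likewise $f_3=0$. Finally, the rows in $\cS_0$ give $f=0$ on $\cS_0$.
\end{proof}

\subsection{The determinant}
Put $Y=p^{-1}L-p^{-\sigma}$.

\begin{prop}\label{det}
There is an automorphism $Y'$ of $\cC$ which agrees with $Y$ on a subspace of $M$ of
codimension $O(p^3)$, which changes $v_0$ by $O(1)$, and which satisfies
$$v(\det Y')=-d_{k,p}\int\max(\sigma,x)\,d\mathfrak m_k(x)+O(p^3).$$
\end{prop}
\begin{proof}
Call an edge \emph{good} if, at both of its ends, the stabilizer is trivial and the edge
is not the one indexed by $\infty$. All but $O(p^3)$ orbits are good. On a good edge write
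$c_b(w)=P_b(w-b)$ in the chart at its end of type 1. The weight decomposition of $P_b\in W$
gives a grading $c=\sum c_\nu$ of the functions supported on good edges, and
$$v_t(c_\nu)=v_0(c_\nu)+t\nu_1\qquad(0\le t\le\tfrac12).$$
Define a valuation $v_\rho$ on $\cC$ by $\min_\nu(v_0(c_\nu)+\rho(\nu))$ on good edges and
by $v_0$ on the others. Let $\cC^0$ consist of the $c$ supported on good edges with all
$c_\nu\in M^0$. It has codimension $O(p^3)$. Put
$$\cF(c,c')=(Yc,c')=p^{-1}\cL(c,c')-p^{-\sigma}(c,c').$$
We claim that $\cF$ is integral on $\cC^0$ for $v_\rho$, and that its reduction has corank
$O(p^3)$.

Let $c,c'\in\cC^0$ have weights $\nu,\nu'$ and $v_0(c)=v_0(c')=0$. We compare the
valuations of the four parts of $\cF(c,c')$ with $\rho(\nu)+\rho(\nu')$.

(i) The error $p^{-1}\cL-\cB_1-\cB_2$ has valuation at least $-1+t(\nu_1+\nu'_1)$, by
Proposition \ref{main}. Use this for $t=\tau$ and $t=\frac12-\tau$, where $\tau>0$ is small
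and $2n\tau<\sigma-1$. By \eqref{lip} the valuation exceeds $\rho(\nu)+\rho(\nu')$. So the
error reduces to zero.

(ii) The term $p^{-\sigma}(c,c')$ vanishes unless $\nu'=-\nu$. It is integral by
\eqref{lip}, and it survives reduction exactly in case (a).

(iii) At a vertex of type 1, Taylor's formula gives
$$\langle c_b,c'_a\rangle=\frac{d^m\bar d^{m'}}{m!\,m'!}
\langle P_b,\partial_z^m\partial_{\bar z}^{m'}P'_a\rangle,\qquad
m=\frac{u+u'}2,\quad m'=\frac{\bar u+\bar u'}2 .$$
The pairing is zero unless $m,m'$ are non-negative integers. The coordinates of
$b\mapsto P_b$ lie in $\cP^\perp$. So $v(\cB_1(c,c'))\ge\min(m,m')$ by Lemma
\ref{kernel}(1). On the other hand $\rho(\nu)+\rho(\nu')\le\frac12\min(m,m')$ by
\eqref{lip}, and $\rho(\nu)+\rho(\nu')\le-\sigma$ if $m=m'=0$. Thus $\cB_1$ is integral,
and it survives only in cases (b) and (c).

(iv) The form $\cB_2$ is integral for $v_{1/2}$. We have $\rho(\nu)\le\nu_1/2$, with
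equality exactly on $\cN$. So $\cB_2$ is integral, and it survives only on $\cN\times\cN$.

We next identify the reduction of (ii) and (iii) at a vertex of type 1. In each summand
${\rm Sym}^r\otimes{\rm Sym}^r$, use for $P'$ a weight basis in which $\partial_z$ and
$\partial_{\bar z}$ are shifts, and use for $P$ the dual basis. By Lemma \ref{kernel}(2),
up to rank $O(p)$ the entry $(\nu,\nu')$ is $-E_r(\nu,\nu')J^m\bar J^{m'}$. Since
$J^m=J^{(u'-r)/2}J^{(u+r)/2}$, and likewise for $\bar J$, these powers disappear after a
change of basis in each weight space. So we obtain $p^2$ copies of $-E_r$.

The block outside $\cN\cup\cU$ therefore has corank $O(p^3)$, by Lemma \ref{invert} and
because $p$ is large. In the block $\cN\cup\cU$, the weights in $\cU$ are paired only with
those in $-\cU$, and this pairing is perfect. So the corank of that block is the corank
of the reduction of $\cB_2$ on the weights in $\Omega=\cN\setminus(-\cU)$.

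To compute it we pass to the chart at the end of type 2. After reversing the sign of
$\nu_1$, its grading of $W$ differs from ours by an element of the stabilizer of the edge
in $G(\Q_p)$. On the reduction of $V$ at the vertex of type 2, this element acts through
the product of a Borel subgroup of $O_3$ with $O_2$. It preserves $v_t$ for $t<\frac12$.
So it can only decrease $\nu_1$ and change the sign of $\nu_2$. Both operations preserve
$\Omega$. Hence, modulo the maximal ideal, we may use the grading of type 2.

Now decompose $W$ under $SO_3\times SO_2$, and argue as above with $\partial_y$ and Lemma
\ref{kernel}(3). Up to rank $O(1)$ at each vertex, $-\cB_2$ becomes a direct sum of Cauchy
matrices $(2/(j+j'))$, where $j=-\nu_1$ and $j'=-\nu'_1$ run over the same set of positive
integers. These are invertible for large $p$. This proves the claim.

By the claim there are subspaces $\cC_1,\cC_2\subset\cC^0$ of codimension $O(p^3)$ whose
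unit balls for $v_\rho$ are perfectly paired by $\cF$. Extend this pairing to a form
$\cF'$ on $\cC$ which is perfect on the unit ball for $v_\rho$. Define $Y'$ by
$(Y'c,c')=\cF'(c,c')$. For $c\in\cC_1$ the vector $Yc-Y'c$ lies in $\cC_2^\perp$, which has
dimension $O(p^3)$. So $Y=Y'$ on a subspace of codimension $O(p^3)$.

The form $(\ ,\ )$ is perfect on the unit ball for $v_0$. Hence $Y'$ changes $v_0$ by at
most $2\max|\rho|$, and $v(\det Y')$ is the sum of $2\rho(\nu)$ over a graded basis on the
good edges. Now apply Lemma \ref{average}.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{slope}}
Put $x_F=1-v(\cL_F)$ and $D=d_{k,p}$. Let $y_F$ be the eigenvalue of $Y$ on $c_F$. Since
$\sigma$ is irrational, $v(y_F)=-\max(\sigma,x_F)$. Let $Y'$ be as in Proposition
\ref{det}, and suppose that it changes $v_0$ by at most $C$.

Fix $\ve>0$. By Proposition \ref{cong} there is an integer $N$, independent of $p$, such
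that $\eta_F\le N-1$ for all but $\ve D$ forms. Call these forms \emph{separated}. If $c$
lies in the span of the separated $c_F$, then
\begin{equation}\label{sep}
\min_Fv_0(\epsilon_Fc)\le v_0(c)\le\min_Fv_0(\epsilon_Fc)+N-1 .
\end{equation}
The operators $Y^N$ and $Y'^N$ agree on a subspace $M_N\subset M$ of codimension
$O(Np^3)=o(D)$.

Let $c\ne0$ be in the span of the separated $c_F$ with $v(y_F)<-C-1$. By \eqref{sep},
$v_0(Y^Nc)<v_0(c)-NC$, so $c\notin M_N$. Hence there are only $o(D)$ such forms.

Let $M'$ be the span of the other separated $c_F$. By \eqref{sep}, $Y^N$ changes $v_0$ by
at most $N(C+2)$ on $M'$. The space $M'\cap M_N$ has codimension $O(\ve D)$, both in $M'$
and in $\cC$. Consider the amount by which $Y^N=Y'^N$ changes the valuation of a generator
of the top exterior power of $M'\cap M_N$. It differs by $O(N\ve D)$ from
$Nv(\det Y|_{M'})$, and by $O(N\ve D)$ from $Nv(\det Y')$. The implied constants do not
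depend on $\ve$. Dividing by $N$ gives
$$\sum_{c_F\in M'}\max(\sigma,x_F)=D\int\max(\sigma,x)\,d\mathfrak m_k(x)+O(\ve D).$$

Now let $\ve\to0$. We see that $x_F\le C+1$ for all but $o(D)$ forms. We also see that
every limit $\mathfrak m$ of the distributions of $\max(1,x_F)$ satisfies
$$\int\max(\sigma,x)\,d\mathfrak m(x)=\int\max(\sigma,x)\,d\mathfrak m_k(x).$$
This holds for all irrational $\sigma>1$, and so for all $\sigma>1$. Differentiating twice
in $\sigma$ shows that $\mathfrak m=\mathfrak m_k$ on $(1,\infty)$. \qed

\subsection{Proof of Theorem \ref{ram}}
Put $c_k=\mathfrak m_k((1,\infty)\setminus\Z)$. For $n\ge4$ the weight $(4,0)$ gives an atom
at $\frac43$, so $c_k>0$. The multiplicity $\dim W_\nu$ depends only on $\nu^++\nu^-$. As
$n\to\infty$, the region $\nu^+>3\nu^-$ carries half of the mass, and $\nu$ equidistributes
modulo 12 in this region and in its complement. Hence
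$$c_k\to\tfrac12\cdot\tfrac34\cdot\tfrac23+\tfrac12\cdot\tfrac34=\tfrac58 .$$

The set $(1,\infty)\setminus\Z$ is open. So by Theorem \ref{slope} and \eqref{rational},
the extension $\Q_F\cdot\Q_p/\Q_p$ is ramified for at least $(c_k-o(1))d_{k,p}$ forms.

Let $r(F)$ be the proportion of the embeddings $\Q_F\to\overline\Q_p$ whose image generates
a ramified extension of $\Q_p$. These embeddings correspond to the Galois conjugates of
$F$. So the mean of $r(F)$ over $HE_k(p)$ is at least $c_k-o(1)$. Since $r(F)\le1$, at
least $(c_k-\ve)d_{k,p}$ forms have $r(F)\ge\ve/2$. For these,
\[v({\rm disc}\,\Q_F)\ge\sum_{\mathfrak p|p}f_{\mathfrak p}(e_{\mathfrak p}-1)
\ge\tfrac12\,r(F)\,[\Q_F:\Q]\ge\tfrac\ve4\,[\Q_F:\Q].\]
\qed

\subsection{Proof of Theorem \ref{deg}}\label{last}
We may assume that $\theta\ge\frac12$. Let $g=[\Q_F:\Q]$, and let $F_1,\dots,F_g$ be the
conjugates of $F$. Let $\lambda_i(\ell)\in[-4,4]$ be the $\ell$-th coefficient of
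$L(s,\Pi_{F_i})$. Take a smooth $\phi\ge0$ supported in $[1,2]$ with $\int\phi=1$. The
hypothesis and the explicit formula \cite[Chapter 5]{IK} give, for $X\ge2$,
$$\sum_{\ell\ne p}\lambda_i(\ell)\lambda_j(\ell)\,\phi(\ell/X)\log\ell
=\delta_{ij}X+O(X^\theta\log p).$$
(This is the usual way to separate representations by small primes; compare \cite{Cr}.
Logarithms are real in this subsection.) For $X=(g\log p)^{2/(1-\theta)}$ this $g\times g$
matrix is diagonally dominant, and so it is invertible.

Hence there are $g$ primes $\ell\le2X$ for which the eigenvalues of $T(\ell)$ on $F$ form
a basis of $\Q_F$ over $\Q$. They are algebraic integers, with conjugates
$\ell^{k-3/2}\lambda_i(\ell)$. By Hadamard's inequality,
$$|{\rm disc}\,\Q_F|^{1/g}\le16\,g\,(2X)^{2k-3}\le(g\log p)^{4k/(1-\theta)}$$
for large $p$. For the forms in Theorem \ref{ram} the left side is at least $p^{\ve/4}$. So
any $\delta<(1-\theta)\ve/(16k)$ is admissible. \qed

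\begin{thebibliography}{KWY}
\bibitem[AV]{AV} Y. Amice and J. V\'elu, Distributions $p$-adiques associ\'ees aux s\'eries de Hecke, Ast\'erisque 24--25 (1975).
\bibitem[An]{An} J. An, Slope distributions of $\cL$-invariants for modular forms, arXiv:2411.03278.
\bibitem[Ar]{Ar} J. Arthur, The endoscopic classification of representations, AMS Colloq. Publ. 61 (2013).
\bibitem[BP]{BP} J. Bergdall and R. Pollack, New phenomena arising from $\cL$-invariants of modular forms, arXiv:2407.17411.
\bibitem[BPR]{BPR} S. Bettin, C. Perret-Gentil and M. Radziwi\l\l, A note on the dimension of the largest simple Hecke submodule, arXiv:1810.02006.
\bibitem[BiM]{BiM} N. Billerey and R. Menares, On the modularity of reducible mod $l$ Galois representations, Math. Res. Lett. 23 (2016).
\bibitem[BrM]{BrM} C. Breuil and A. M\'ezard, Multiplicit\'es modulaires et repr\'esentations de $GL_2(\Z_p)$ et de ${\rm Gal}(\overline\Q_p/\Q_p)$ en $\ell=p$, Duke Math. J. 115 (2002).
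\bibitem[Br]{Br} A. Brumer, The rank of $J_0(N)$, Ast\'erisque 228 (1995).
\bibitem[Cr]{Cr} Criteria for the quasi-Riemann hypothesis for automorphic $L$-functions, arXiv:2612.41354.
\bibitem[DK]{DK} W. Duke and E. Kowalski, A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations, Invent. Math. 139 (2000).
\bibitem[Ga]{Ga} W. T. Gan, The Saito--Kurokawa space of $PGSp_4$ and its transfer to inner forms, Progr. Math. 258 (2008).
\bibitem[GT]{GT} T. Gee and O. Ta\"ibi, Arthur's multiplicity formula for $GSp_4$ and restriction to $Sp_4$, J. \'Ec. polytech. Math. 6 (2019).
\bibitem[GR]{GR} L. Gehrmann and G. Rosso, Big principal series, $p$-adic families and $\cL$-invariants, arXiv:2005.12799.
\bibitem[GS]{GS} R. Greenberg and G. Stevens, $p$-adic $L$-functions and $p$-adic periods of modular forms, Invent. Math. 111 (1993).
\bibitem[HI]{HI} K. Hashimoto and T. Ibukiyama, On class numbers of positive definite binary quaternion hermitian forms I, II, J. Fac. Sci. Univ. Tokyo Sect. IA 27 (1980), 28 (1981).
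\bibitem[Is]{Is} H. Ishimoto, The endoscopic classification of representations of non-quasi-split odd special orthogonal groups, arXiv:2301.12143.
\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, Analytic number theory, AMS Colloq. Publ. 53 (2004).
\bibitem[KWY]{KWY} H. H. Kim, S. Wakatsuki and T. Yamauchi, Equidistribution theorems for holomorphic Siegel modular forms for $GSp_4$; Hecke fields and $n$-level density, arXiv preprint (2018).
\bibitem[LS]{LS} M. Lipnowski and G. Schaeffer, Detecting large simple rational Hecke modules for $\Gamma_0(N)$ via congruences, IMRN (2020).
\bibitem[Lu]{Lu} W. L\"uck, Approximating $L^2$-invariants by their finite-dimensional analogues, Geom. Funct. Anal. 4 (1994).
\bibitem[MS]{MS} M. R. Murty and K. Sinha, Effective equidistribution of eigenvalues of Hecke operators, J. Number Theory 129 (2009).
\bibitem[OA]{OA} OpenAI, The quasi-Riemann hypothesis: a zero-free half-plane ${\rm Re}\,s>7/8$, preprint (2026).
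\bibitem[RW]{RW} M. R\"osner and R. Weissauer, Global liftings between inner forms of $GSp(4)$, arXiv:2103.14715.
\bibitem[Ro]{Ro} E. Royer, Facteurs $\Q$-simples de $J_0(N)$ de grande dimension et de grand rang, Bull. Soc. Math. France 128 (2000).
\bibitem[SS]{SS} K. Sakugawa and S. Sugiyama, Integrality of Hecke eigenvalues and the growth of Hecke fields, arXiv:2401.11716.
\bibitem[SZ]{SZ} P. Sarnak and N. Zubrilina, Convergence to the Plancherel measure of Hecke eigenvalues, arXiv:2201.03523.
\bibitem[Sc]{Sc} R. Schmidt, Iwahori-spherical representations of $GSp(4)$ and Siegel modular forms of degree 2 with square-free level, J. Math. Soc. Japan 57 (2005).
\bibitem[Se1]{Se1} J.-P. Serre, R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$, J. Amer. Math. Soc. 10 (1997).
\bibitem[Se2]{Se2} J.-P. Serre, Algebraic groups and class fields, Grad. Texts in Math. 117.
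\bibitem[ST]{ST} S. W. Shin and N. Templier, On fields of rationality for automorphic representations, Compos. Math. 150 (2014).
\bibitem[Te]{Te} J. Teitelbaum, Values of $p$-adic $L$-functions and a $p$-adic Poisson kernel, Invent. Math. 101 (1990).
\bibitem[We]{We} R. Weissauer, Endoscopy for $GSp(4)$ and the cohomology of Siegel modular threefolds, Lecture Notes in Math. 1968 (2009).
\end{thebibliography}
\end{document}
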